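# Squeeze singularities and blow-up of the magnetic field in ideal incompressible MHD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove finite-time blow-up from analytic, finite-energy data for the ideal incompressible plasma–vacuum system in two and three dimensions. The plasma closes, at a single point, the vacuum layer that separates it from a conducting wall. The interface has a $C^2$ limit, but the magnetic field and the pressure become unbounded.

In two dimensions, with constant wall current, the field grows like $(T-t)^{-1/4}$ with an explicit profile, and the current collapses to a Dirac mass. In three dimensions the blow-up occurs even in the closed, energy-conserving system. The velocity gradient blows up as well, and the non-collinearity condition holds uniformly. We also show that a nontrivial vacuum field cannot be analytic at a nondegenerate three-dimensional contact.

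The proof is a contraction argument in analytic norms whose radius shrinks to zero at the contact point.

## 1. Introduction

In a splash, the boundary of a fluid touches itself while the unknowns remain regular. Córdoba, Enciso and Hernandez [CEH] studied what changes when the closing gap contains an active field. For the planar plasma–vacuum system of ideal MHD they constructed *splash–squeeze* singularities, at which the vacuum magnetic field is pinched off. In their solutions the field retreats from the gap and vanishes to infinite order at the contact point. Analyticity is lost, but Sobolev norms stay bounded.

This leaves open whether squeezing can make a solution blow up. We show that it can. In our solutions the field is forced through the gap and becomes infinite there. It then pushes back on the plasma with unbounded pressure, and the main task is to prove that the gap closes anyway.

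### 1.1. The ideal MHD system

Let $d\in\{2,3\}$, $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $x=(x',x_d)$. The chamber $\mathbb T^{d-1}\times(0,1)$ has a floor $\{x_d=0\}$ and a perfectly conducting wall $\{x_d=1\}$. The plasma $\Omega(t)$ rests on the floor, and the vacuum $\mathcal V(t)$ lies between the interface $\Gamma(t)$ and the wall. The equations are
$$
\partial_tu+u\cdot\nabla u=b\cdot\nabla b-\nabla p,\quad \partial_tb+u\cdot\nabla b=b\cdot\nabla u,\quad \operatorname{div}u=\operatorname{div}b=0\quad\text{in }\Omega(t),\tag{1.1}
$$
$$
\operatorname{div}h=0,\quad\operatorname{curl}h=0\quad\text{in }\mathcal V(t),\tag{1.2}
$$
$$
n\cdot b=n\cdot h=0,\quad p=\tfrac12|h|^2\quad\text{on }\Gamma(t).\tag{1.3}
$$
The interface moves with $u$. The fields $u,b$ are tangent to the floor, and $h$ is tangent to the wall. Given a constant $I\ne0$, one of the following conditions determines $h$.

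- **(C)** The circulation of $h$ along the wall equals $I$ in the $x_1$ direction and, if $d=3$, vanishes in the $x_2$ direction. This prescribes the total wall current, as in [CEH].
- **(F)** For $d=3$, the flux of $h$ through $\{x_1=0\}$ equals $I$ and its flux through $\{x_2=0\}$ vanishes. The system is then closed, and the total energy is conserved.

### 1.2. Main results and strategy of the proof

The solutions below are classical on $[0,T)$ and analytic in space, up to the boundary, for each $t<T$. Theorem 6.4 describes an infinite-dimensional family of data for which the first two theorems hold.

**Theorem 1.1.** *Let $d=2$. There are analytic data and a solution of (1.1)–(1.3) and (C) with the following properties.*

1. *Contact: $\Gamma(t)$ converges in $C^4$, as $t\to T$, to a graph that touches the wall at exactly one point $(x_*,1)$. The fields $u,b$ and the energy stay bounded.*
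2. *Blow-up of the field: for some $L>0$ and $\ell_*=L(T-t)^{1/4}$, uniformly in $\mathcal V(t)$,*
$$
h(t,x)=\frac{\sqrt2\,I}{\pi\ell_*}\,\frac{e_1}{1+((x_1-x_*)/\ell_*)^4}+o(\ell_*^{-1}).
$$
*The wall current $h_1(t,\cdot,1)$ converges weakly to $I\delta_{x_*}$.*
3. *Blow-up in the plasma: $\|p(t)\|_{L^\infty}\approx(T-t)^{-1/2}$, and $u$ is unbounded in $C^{1,\alpha}$ for every $\alpha>0$.*
4. *Stability condition: $|b|$ is bounded below on $\Gamma(t)$, uniformly in $t$.*

**Theorem 1.2.** *Let $d=3$ and $0<\kappa\le1/6$. For either (C) or (F), there are analytic data and a solution of (1.1)–(1.3) with the following properties.*

1. *Contact: $\Gamma(t)$ converges in $C^2$ to a graph that touches the wall at exactly one point, with nondegenerate second fundamental form. The fields $u,b$ and the energy stay bounded.*
2. *Blow-up of the field:* $(T-t)^{-\kappa/2}\lesssim\|h(t)\|_{L^\infty}\lesssim(T-t)^{-1/7}$.
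3. *Blow-up in the plasma: $p\gtrsim(T-t)^{-\kappa}$ and, for $t$ near $T$, $-\partial_3u_3\gtrsim(T-t)^{-\kappa}$ along the trajectory that reaches the wall.*
4. *Stability condition: $|b\times h|$ is bounded below on $\Gamma(t)$, uniformly in $t$.*

Reflecting the second solution across the floor and the wall gives a solution with no walls, in which two faces of one plasma layer collide.

In [CEH, §7.1] it is suggested that analytic splash–squeezes do not exist in three dimensions. We confirm this for nondegenerate contacts.

**Theorem 1.3.** *Suppose that near $0\in\mathbb R^3$ the vacuum is $\{f_-<x_3<f_+\}$, where $f_\pm=O(|x'|^2)$ are smooth and $\nabla^2(f_+-f_-)(0)$ is positive definite. Let $h$ be smooth near $0$, satisfy (1.2) in the vacuum, and be tangent to both graphs. Then $h$ vanishes to infinite order at $0$. In particular, if $h$ is analytic at $0$, it vanishes in the component of the vacuum adjacent to $0$.*

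The following heuristic explains the choice of geometry. Put $\tau=T-t$. A gap of height $\tau+|x'|^m$ has a neck of width $\ell=\tau^{1/m}$. A pressure $P$ on the neck changes the plasma velocity by about $P\tau/\ell$, so the motion should survive if $P\ll\ell^{1-m}$.

In two dimensions $P\sim\ell^{-2}$, which requires $m>3$. We therefore aim at a quartic contact, by adjusting four coefficients of the initial interface. In three dimensions the field can partly go around the neck. We take $m=2$ and direct the field along the flatter principal direction, where it is weak enough.

The equations lose two derivatives on the flow map, so we work with analytic norms. Their radius near the contact is proportional to $\ell$. We prove elliptic estimates in these norms with no additional loss, uniformly as the gap closes. Integrating the acceleration twice in time recovers both derivatives with a small constant. A single contraction then produces the solution on all of $[0,T)$.

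The results have limits. In two dimensions (C) is essential: with a fixed nonzero flux, energy conservation excludes a Lipschitz contact. In three dimensions we use reflection symmetry and do not identify the exact exponent. We make no claim about generic data.

### 1.3. Literature review

Splash singularities for water waves were constructed in [CCFGG, CS]. Smooth splashes between two fluids were excluded in [FIL]. For MHD without a vacuum field, self-intersections were obtained in [HY, HLZ, LY1]. The closest work is [CEH], where the vacuum field is nontrivial but bounded.

Other blow-up mechanisms have appeared recently. Luo and Yang [LY2] construct collapsing cavities for the free-boundary Euler equations. Dai and Yang [DY] prove blow-up of the current density for ideal MHD in $\mathbb R^3$, with the velocity and magnetic field remaining Hölder continuous. We know of no earlier finite-energy solution of (1.1)–(1.3) with smooth data whose magnetic field becomes unbounded.

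Item 4 in Theorems 1.1 and 1.2 gives the stability conditions used in the Sobolev well-posedness theory [LL, SWZ, LX]. Those papers prescribe the tangential field on the wall. We do not use their results, and we do not discuss uniqueness.

Collisions of *rigid* bodies in a perfect fluid lead to a related Neumann problem [MR, Co], but there the shape of the gap is given. At a fixed time, our three-dimensional vacuum problem is an insulated conductivity problem. From that subject we take the repeated reflection of a thin layer [BLY], the reduction by vertical averaging, and the use of barriers [DLY1, DLY2, We].

Decreasing radii of analyticity are classical [Ni]; see [Pi] for an MHD interface. Estimating high derivatives on small balls goes back to [MN]. Taking the supremum in time inside the analytic norm follows an idea of Chemin [Ch].

### 1.4. Organization of the paper

Section 2 introduces the data and the norms. Sections 3 and 4 estimate the vacuum field and the pressure. Section 5 constructs the solution, and Section 6 proves that it blows up. Section 7 proves Theorem 1.3.

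## 2. General setup

### 2.1. Initial data

We reflect the plasma across the floor and use labels $a\in\Sigma=\mathbb T^{d-1}\times[-1,1]$. Put $a_*=(0,1)$. The reflections we impose are that of $a_2$ if $d=2$, and those of all three coordinates if $d=3$. A function is *symmetric* if it is invariant under them. A map or vector field is symmetric if it commutes with them.

Define
$$
\begin{array}{llll}
d=2:& m=4,& G=(1-\cos a_1)^2,& \mathcal P=\operatorname{span}\{1,\cos a_1,\sin a_1,\sin2a_1\},\\
d=3:& m=2,& G=\kappa(1-\cos a_1)+1-\cos a_2,& \mathcal P=\mathbb R.
\end{array}
$$
The $(m-1)$-jet at $0$ of a symmetric function of $a'$ is the jet of exactly one element of $\mathcal P$.

**Definition 2.1.** Fix analytic divergence-free fields $V,B$ on $\Sigma$ such that:

- $V$ is symmetric and $V_d(a_*)>0$;
- $B$ is tangent to $\partial\Sigma$, commutes with the reflection of $a_d$, and commutes up to sign with the other imposed reflections.

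Fix also a symmetric analytic function $H(a')=O(|a'|^m)$. For small $\eta>0$ and small $\lambda\in\mathcal P$, set
$$
f_\lambda=1-\eta G-\eta^2H-\lambda,\quad X^\lambda=(a',f_\lambda a_d),\quad U^\lambda=f_\lambda^{-1}(V\cdot\nabla)X^\lambda,\quad\beta=B/f_\lambda.
$$
The initial plasma is $\{0<x_d<f_\lambda\}$. The initial fields are given by $u_0\circ X^\lambda=U^\lambda$ and $b_0\circ X^\lambda=(\beta\cdot\nabla)X^\lambda$.

Both fields are divergence-free by the Piola identity. One example is $V=\nabla(\cos a_1\cosh a_d)$, $B=e_{d-1}$, $H=0$.

Rescaling time multiplies $V,B,I$ by a common positive constant. We use this to assume that $V_d(a_*)=\eta$.

The parameters are chosen in the order $r_0,\eta,T$, where $r_0$ is a radius of analyticity introduced below. Constants $C,c$ are independent of $\eta$ and $T$. The symbols $\lesssim$, $\approx$ and $O(\cdot)$ allow dependence on $\eta$ and the data, but not on $T$.

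### 2.2. Lagrangian formulation

Let $X$ be the flow map, $U=X_t$ and $b=(\beta\cdot\nabla)X$. We solve
$$
X_{tt}=\mathcal N:=(\beta\cdot\nabla)^2X-(\nabla X)^{-T}\nabla p,\qquad (X,U)(0)=(X^\lambda,U^\lambda),\tag{2.1}
$$
$$
\Delta_Xp=\operatorname{tr}\big(\nabla b\,(\nabla X)^{-1}\big)^2-\operatorname{tr}\big(\nabla U(\nabla X)^{-1}\big)^2,\qquad p|_{a_d=\pm1}=P.\tag{2.2}
$$
Here $\Delta_X$ is the pulled-back Laplacian, and $P(t,a')=\frac12|h|^2(t,X(t,a',1))$.

**Lemma 2.2.** *Let $X$ be a symmetric solution of (2.1)–(2.2) consisting of diffeomorphisms, with the interface below the wall. Then $X$ defines a solution of (1.1)–(1.3).*

*Proof.* The momentum and induction equations and the boundary conditions are immediate. On the floor they follow from symmetry.

Put $\omega=\log(\det\nabla X/f_\lambda)$. In labels, the Eulerian divergences are $\operatorname{div}u=\omega_t$ and $\operatorname{div}b=\beta\cdot\nabla\omega$. Taking the divergence of the momentum equation and using (2.2) gives $\omega_{tt}=(\beta\cdot\nabla)^2\omega$, with zero initial data. The field $f_\lambda\beta$ is divergence-free and tangent to $\partial\Sigma$, so $\int f_\lambda(\omega_t^2+(\beta\cdot\nabla\omega)^2)$ is conserved. Hence $\omega=0$. ∎

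### 2.3. Weights and analytic norms

For $0\le t<T\le1$, let
$$
\tau=T-t,\qquad\ell=\tau^{1/m},\qquad\rho=\min\{1,\ \ell+|a'|+1-|a_d|\},
$$
where $|a'|$ is the distance to $0$ in the torus. The vacuum field will be measured by the weight
$$
W=\ell^3\rho^{-4}\quad(d=2),\qquad W=\rho^{-2/7}\quad(d=3).
$$
Put $\nu=1/4$ if $d=2$ and $\nu=3/14$ if $d=3$. The pressure will be measured by $\Pi=\tau^{\nu-1}\ell^{3/2}\rho^{-1/2}$. Since $\ell\le\rho\le1$,
$$
W^2\le\Pi,\qquad1\le\Pi,\qquad\Pi/\rho\le\tau^{\nu-1}.\tag{2.3}
$$

Let $r(t)=r_0\exp((\tau/T)^{\nu/2}-1)$. Both $r$ and $\rho$ decrease in time, and $r_0/e\le r\le r_0$.

We consider functions that are continuous in $t\in[0,T)$ with values in $C^\infty$. With $|\nabla^nf|=\max_{|\alpha|=n}2^{-\alpha_d}|\partial^\alpha f|$, define
$$
N_n(f;w)=\frac1{n!}\sup_{t,a}\frac{(r\rho)^n|\nabla^nf|}{w},\qquad\|f\|_{k,w}=\sum_{n\ge0}(n+1)^kN_n(f;w),
$$
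$$
[f]=\sum_{n\ge0}\frac{(n+1)^3}{n!}\sup_{t,a}\,r^n\rho^{(n-m)_+}|\nabla^nf|.
$$
We write $\|f\|_k=\|f\|_{k,1}$. For functions of $a'$, or of $(a',z)$ with $z\in[0,1]$, the same definitions apply. In that case $\nabla$ acts only on $a'$, the weight $\rho$ is evaluated at $a_d=1$, and the supremum includes $z$.

The Leibniz rule and a shift of the index $n$ give, for $k\ge0$,
$$
\|fg\|_{k,ww'}\le C\|f\|_{k,w}\|g\|_{k,w'},\qquad\|\nabla f\|_{k,w/\rho}\le C\|f\|_{k+1,w},\qquad\|\nabla f\|_2\le C[f].\tag{2.4}
$$
In particular, matrices close to the identity in $\|\cdot\|_k$ can be inverted by a Neumann series.

Set $G_\tau=\tau+G$. On a complex neighborhood of $a'$ of radius $c\rho$, the modulus of $G_\tau$ is comparable to $\rho^m$. For small $r_0$, Cauchy's estimates give
$$
|\nabla^jG_\tau|\le C_0^j\,j!\,\rho^{-j}G_\tau,\qquad\|G_\tau\|_{3,\rho^m}+\|G_\tau^{-1}\|_{3,\rho^{-m}}\le C,\tag{2.5}
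$$
where $C_0$ depends only on $G$. We also take $r_0$ small relative to the radii of analyticity of $V,B,H$. Then $\|H\|_{3,\rho^m}\le C$, and $\nabla X^\lambda,U^\lambda,\beta$ are bounded and Lipschitz in $\lambda$ in the norms $\|\cdot\|_k$ and $[\cdot]$.

## 3. Estimates in the pinched vacuum

### 3.1. Flattening the gap

Let $\Xi=X'(t,a',1)$ be the horizontal position of the interface, and let $g=1-X_d(t,a',1)$ be the gap. We parametrize the vacuum by
$$
S=\mathbb T^{d-1}\times[0,1]\ni(a',z)\longmapsto(\Xi,\,1-zg).
$$
Put $\gamma=\eta G_\tau$, $q=g/\gamma$ and $D=(\nabla,\gamma^{-1}\partial_z)$.

We write $h=\sigma(t)\nabla_x\phi$, where $\phi-a_1$ is periodic. The chain rule gives
$$
\nabla_x\phi=\mathsf MD\phi:=\big((\nabla\Xi)^{-T}(\nabla\phi-zq^{-1}\nabla g\,D_d\phi),\ -q^{-1}D_d\phi\big).
$$
With $\mathsf A=q\det(\nabla\Xi)\,\mathsf M^T\mathsf M$, the Neumann problem for $\phi$ is
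$$
\int_S\gamma\,\mathsf AD\phi\cdot D\psi=0\quad\text{for all periodic }\psi.\tag{3.1}
$$
We treat it as a perturbation of the following problem for a periodic function $\phi$:
$$
\int_S\gamma\,(D\phi-F)\cdot D\psi=0\quad\text{for all periodic }\psi.\tag{3.2}
$$
When $d=3$, we take $\phi$ odd in $a_1$ and even in $a_2$, and $F$ has the parities of $D\phi$.

### 3.2. Linear estimates

The first lemma is local and needs no parity assumption. Its constants do not depend on the thickness of the gap.

**Lemma 3.1.** *Let $\phi,F$ be smooth and satisfy (3.2). If $0<R\le c\rho(t,a_0')$, then for every constant $c_0$,*
$$
\max_z|D\phi(a_0',z)|\le C\sup_{|a'-a_0'|<R,\ z}\Big(\frac{|\phi-c_0|}R+|F|+R|\nabla F|+\frac R\rho|D\phi|\Big).
$$
*The constants $c,C$ depend only on $G$.*

*Proof.* Put $\gamma_0=\gamma(a_0')$, $y=\gamma_0z$, $s=\gamma/\gamma_0$ and $v=D_d\phi-F_d$. On the ball, $1/2\le s\le2$ and $|\nabla s|\le C/\rho$. The equation reads
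$$
\operatorname{div}\big(s(\nabla\phi-F')\big)+\partial_yv=0,\qquad\partial_y\phi=s(v+F_d),\qquad v|_{y=0,\gamma_0}=0.
$$
Reflect $\phi,F'$ evenly and $v,F_d$ oddly across the planes $y\in\gamma_0\mathbb Z$. The two equations then hold weakly in a full ball of radius $R$ in $\mathbb R^d$.

They form a uniformly elliptic equation for $\phi$. By Caccioppoli's inequality, the root mean square of $D\phi$ and $v$ on the half ball is at most $C\sup(R^{-1}|\phi-c_0|+|F|)$.

Differentiating in $a_j$ gives an equation for $\partial_j\phi$. Differentiating in $y$ gives
$$
\operatorname{div}\big(s\nabla(s(v+F_d))\big)+\partial_y^2v=\partial_y\operatorname{div}(sF').
$$
Thus $\partial_j\phi$ and $v$ each solve a uniformly elliptic equation in divergence form. In both cases the right side is the divergence of a field bounded by $C(|\nabla F|+\rho^{-1}|F|+\rho^{-1}|D\phi|)$. The local boundedness theorem [GT, Theorem 8.17] finishes the proof. ∎

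In three dimensions we use an explicit barrier. If $G_*=\delta+\kappa_1(1-\cos a_1)+\kappa_2(1-\cos a_2)$ and $\zeta=\sin a_1\,G_*^{-k}$, differentiation gives
$$
\operatorname{div}(G_*\nabla\zeta)=\zeta\Big(-G_*+(1-3k)\kappa_1\cos a_1-k\kappa_2\cos a_2+k^2\frac{|\nabla G_*|^2}{G_*}\Big).\tag{3.3}
$$

**Lemma 3.2.** *If $\phi$ solves (3.2), the oscillation of $\bar\phi=\int_0^1\phi\,dz$ on a ball of radius $\rho/2$ is at most $C\rho W\|F\|_{2,W}$.*

*Proof.* Normalize $\|F\|_{2,W}=1$. Test functions independent of $z$ give
$$
\operatorname{div}(G_\tau\nabla\bar\phi)=f:=\operatorname{div}(G_\tau\bar F').
$$

If $d=2$, then $\partial_1\bar\phi=\bar F_1+c_1/G_\tau$, where $c_1=-\int\bar F_1\big/\int G_\tau^{-1}$. Since $\int W\le C$ and $\int G_\tau^{-1}\ge c\ell^{-3}$, we get $|\partial_1\bar\phi|\le CW$.

If $d=3$, then $|f|\le C\rho W$ and $|\nabla f|\le CW$. Also $f$ vanishes at $a_1=0,\pi$, so $|f|\le CW|\sin a_1|$.

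Apply (3.3) with $G_*=G_\tau$ and $k=1/7$. We have $|\nabla G_\tau|^2\le2G_\tau$ and $-G_\tau-k\cos a_2\le-k$. The bracket is therefore at most
$$
\tfrac47\cdot\tfrac16-\tfrac17+\tfrac2{49}=-\tfrac1{147}.
$$
The maximum principle on $(0,\pi)\times\mathbb T$ gives $|\bar\phi|\le C\zeta\le C\rho W$. ∎

**Proposition 3.3.** *If $r_0$ and $\eta$ are small, the solution of (3.2) satisfies $\|D\phi\|_{2,W}\le C\|F\|_{2,W}$.*

*Proof.* We omit the weight $W$ from $N_n$. We first take suprema over $t\le T'<T$, so that each $N_n(D\phi)$ is finite. At the end we let $T'\to T$.

Note that $|\phi-\bar\phi|\le\gamma\max_z|D_d\phi|\le C\eta\rho WN_0(D\phi)$. Lemmas 3.1 and 3.2, with $R=\theta\rho$, give
$$
N_0(D\phi)\le C\theta^{-1}\|F\|_{2,W}+C_1(\theta+\eta/\theta)N_0(D\phi),
$$
where $C_1$ depends only on $G$. Choose $\theta$ and then $\eta$ small. This bounds $N_0(D\phi)$.

Now let $\alpha$ be a horizontal multi-index of length $n\ge1$, and put $\mathcal CQ=\gamma^{-1}\partial^\alpha(\gamma Q)-\partial^\alpha Q$. Then
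$$
D\partial^\alpha\phi=\partial^\alpha D\phi+(0,\mathcal CD_d\phi),
$$
and $\partial^\alpha\phi$ solves (3.2) with right side
$$
\partial^\alpha F+(\mathcal CF'-\mathcal C\nabla\phi,\ \mathcal CD_d\phi).
$$
Apply Lemma 3.1 with $c_0=0$ and $R=Kr\rho/n$, where $K\ge1$ and $Kr_0$ is small. On this ball $\rho^n$ and $W$ vary by bounded factors. In the next two displays, $C$ depends only on $G$.

By the Leibniz rule and (2.5),
$$
\frac{(r\rho)^n}{n!\,W}\big(|\mathcal CQ|+R|\nabla\mathcal CQ|\big)\le CK\sum_{j=0}^n(C_0r_0)^{\max(j,1)}N_{n-j}(Q).
$$
Also $|\partial^\alpha\phi|\le|\nabla^{n-1}D\phi|$. Hence
$$
\begin{aligned}
N_n(D\phi)\le{}&\frac CKN_{n-1}(D\phi)+CK\big(N_n(F)+N_{n+1}(F)\big)\\
&+CK\sum_{j=0}^n(C_0r_0)^{\max(j,1)}\big(N_{n-j}(D\phi)+N_{n-j}(F)\big).
\end{aligned}
$$
Multiply by $(n+1)^2$ and sum over $1\le n\le n_0$. The terms containing $D\phi$ on the right have order at most $n_0$ and total coefficient at most $C(K^{-1}+Kr_0)$. Choose $K$ large and then $r_0$ small to absorb them, and let $n_0\to\infty$. ∎

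### 3.3. Magnetic field estimates

**Proposition 3.4.** *There is $\varepsilon_0>0$, independent of $\eta$ and $T$, with the following property. If $\Xi,g$ are symmetric and*
$$
\|\nabla\Xi-\mathrm{Id}\|_2+\|g/\gamma-1\|_2+\|\nabla g\|_2\le\varepsilon_0,\tag{3.4}
$$
*then*
$$
\|D\phi\|_{2,W}\le C,\qquad|\sigma|\approx1,\qquad\|h\|_{2,W}+\|P\|_{2,\Pi}\lesssim1.
$$
*In the norm $\|\cdot\|_{2,\Pi}$, the function $P$ is Lipschitz with respect to the three quantities in (3.4), uniformly in $T$.*

*Proof.* By (2.4), $\|\mathsf A-\mathrm{Id}\|_2\le C\varepsilon_0$. The matrices $\mathsf M,\mathsf A$ are Lipschitz functions of those three quantities. Define
$$
\phi_0=2\pi\int_0^{a_1}G_\tau^{-1}\Big/\int_{\mathbb T}G_\tau^{-1}\quad(d=2),\qquad\phi_0=a_1\quad(d=3).
$$
In both cases $\|D\phi_0\|_{2,W}\le C$.

The periodic function $\tilde\phi=\phi-\phi_0$ must solve (3.2) with $F=(\mathrm{Id}-\mathsf A)D\tilde\phi-\mathsf AD\phi_0$, which has the required parities. By Proposition 3.3, iteration of this equation converges for small $\varepsilon_0$. The limit is the weak solution of (3.1), which is smooth by elliptic regularity. This bounds $D\phi$. Subtracting the equations for two geometries gives Lipschitz dependence.

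Under (C), $\sigma=I/2\pi$. Under (F), $\sigma=2\pi I/E$, where $E=\int_S\gamma\,\mathsf AD\phi\cdot D\phi$. Here $E\le C\eta$ because $\gamma W^2\le C\eta$. Also $E\ge c\eta$, because $\int\partial_1\phi\,da_1=2\pi$ and $\gamma\ge c\eta$ for $|a_2|\ge1$. So $\sigma$ is also Lipschitz in the geometry.

Finally, $h=\sigma\mathsf MD\phi$ and $P=\frac12|h|^2|_{z=1}$, and $W^2\le\Pi$. ∎

## 4. Pressure estimates

**Lemma 4.1.** *If $\Delta p=f$ in $\Sigma$ and $p=P$ on $a_d=\pm1$, then, for small $r_0$,*
$$
\|p\|_{2,\Pi}\le C\big(\|f\|_{0,\Pi/\rho^2}+\|P\|_{2,\Pi}\big).
$$

*Proof.* We first construct a barrier. Let $s$ be the distance from $(0,1+\ell)$, and let $\vartheta$ be the angle at that point measured from $-e_d$. Take $s^{-1/2}\cos(3\vartheta/4)$ if $d=2$, and $s^{-1/2}$ if $d=3$. Near $a_*$, this function is comparable to $\rho^{-1/2}$, and its Laplacian is at most $-c\rho^{-5/2}$.

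Cut it off near $a_*$, add its mirror image, and add a large multiple of $2-a_d^2$. The result is a function $\zeta$ comparable to $\rho^{-1/2}$ with $-\Delta\zeta\ge c\rho^{-5/2}$ on $\Sigma$. The maximum principle now bounds $N_0(p;\Pi)$.

For $n\ge1$, let $\alpha$ be horizontal of length $n-1$. The interior and boundary gradient estimates for Poisson's equation give
$$
|\nabla\partial^\alpha p|\le C\sup\big(R^{-1}|\partial^\alpha p|+R|\partial^\alpha f|+|\nabla^nP|+R|\nabla^{n+1}P|\big).
$$
The supremum is over a ball of radius $R=Kr\rho/n$, and the terms with $P$ occur only if the ball meets $\partial\Sigma$.

The identity $\partial_d^2p=f-\sum_{j<d}\partial_j^2p$ and the factor $2^{-\alpha_d}$ in our definition imply
$$
|\nabla^np|\le\max_{|\alpha|=n,\ \alpha_d\le1}|\partial^\alpha p|+|\nabla^{n-2}f|,
$$
where the last term is absent for $n=1$. With the weights in the statement, we obtain
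$$
N_n(p)\le\frac CKN_{n-1}(p)+CK\Big(\frac{N_{n-1}(f)+N_{n-2}(f)}{n^2}+N_n(P)+N_{n+1}(P)\Big).
$$
Here $C$ is independent of $K$ when $Kr_0$ is small. Fix $K$ large, multiply by $(n+1)^2$ and sum. ∎

**Proposition 4.2.** *Decrease $\varepsilon_0$ if necessary. Suppose $\|\nabla X-\mathrm{Id}\|_2\le\varepsilon_0$, and that $\|U\|_1$, $\|\beta\|_2$ and $\|P\|_{2,\Pi}$ are bounded. Then*
$$
\|p\|_{2,\Pi}+\|\mathcal N\|_{1,\tau^{\nu-1}}\lesssim1.
$$
*In these norms $\mathcal N$ is Lipschitz in $(\nabla X,U,\beta,P)$, uniformly in $T$.*

*Proof.* By (2.4),
$$
\|(\Delta_X-\Delta)p\|_{0,\Pi/\rho^2}\le C\varepsilon_0\|p\|_{2,\Pi}.
$$
The right side of (2.2) is bounded and Lipschitz in $\|\cdot\|_{0,\rho^{-2}}$, and $\Pi\ge1$. Lemma 4.1 and a Neumann series give the bound and Lipschitz dependence for $p$.

Thus $(\nabla X)^{-T}\nabla p$ is controlled in $\|\cdot\|_{1,\Pi/\rho}$, while $(\beta\cdot\nabla)^2X$ is controlled in $\|\cdot\|_{1,1/\rho}$. Both weights are at most $\tau^{\nu-1}$ by (2.3). ∎

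## 5. Forward-in-time construction

The unknown is the acceleration $Z$. We seek it in the Banach space of symmetric fields with norm $\|Z\|=\|Z\|_{1,\tau^{\nu-1}}$. Set
$$
Y(t)=\int_0^t(t-s)Z(s)\,ds,\qquad X=X^\lambda+tU^\lambda+Y.
$$

### 5.1. Recovering two derivatives

**Lemma 5.1.** *We have $[Y]+\|Y_t\|_1\le CT^\nu\|Z\|$. As $t\to T$, $Y$ converges in $C^m$ and $Y_t$ converges uniformly.*

*Proof.* The bound on $Y_t$ follows because $r\rho$ decreases in time.

Let $\vartheta(t)=(\tau/T)^{\nu/2}$. For $s\le t$, the inequalities $\rho(t)\le\rho(s)$ and $\rho(s)^m\ge T-s$ give
$$
\frac{r(t)^n\rho(t)^{(n-m)_+}}{n!}|\nabla^nZ(s)|\le N_n(Z;\tau^{\nu-1})\,(T-s)^{\nu-2}e^{-n(\vartheta(s)-\vartheta(t))}.
$$
We have $(T-s)^{\nu-2}=CT^\nu|\vartheta'(s)|^2$. Since $|\vartheta'|$ increases, $(t-s)|\vartheta'(s)|\le\vartheta(s)-\vartheta(t)$. Therefore
$$
\int_0^t(t-s)(T-s)^{\nu-2}e^{-n(\vartheta(s)-\vartheta(t))}\,ds\le CT^\nu\int_0^1ye^{-ny}\,dy\le\frac{CT^\nu}{(n+1)^2}.
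$$
Summing over $n$ bounds $[Y]$.

For $j\le m$, both $|Z(s)|$ and $(t-s)|\nabla^jZ(s)|$ are at most $C(T-s)^{\nu-1}\|Z\|$. Dominated convergence gives the limits. ∎

### 5.2. Closing the gap at time $T$

Let $y=Y_d|_{a_d=1}$ and $v^\lambda=U^\lambda_d|_{a_d=1}$. Then $v^\lambda(0)=\eta+O(|\lambda|)$, and
$$
g=\gamma+\eta^2H+e,\qquad e=\lambda-tv^\lambda-y-\eta\tau.\tag{5.1}
$$

**Lemma 5.2.** *Fix $M$ and take $T$ small. For each $Z$ with $\|Z\|\le M$, there is a unique small $\lambda\in\mathcal P$ such that the $(m-1)$-jet of $e(T,\cdot)$ vanishes at $0$. With constants depending on $M$,*
$$
|\lambda|+\|e\|_{3,\rho^m}\lesssim T^\nu,\qquad|\lambda-\tilde\lambda|+\|e-\tilde e\|_{3,\rho^m}\lesssim T^\nu\|Z-\tilde Z\|.
$$

*Proof.* The condition says that $\lambda$ has the same jet as $Tv^\lambda+y(T)$. For small $T$ this is a contraction on a fixed small ball of $\mathcal P$. Lemma 5.1 gives both estimates for $\lambda$.

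By (5.1) and Lemma 5.1, the terms of order $n\ge m$ in $\|e\|_{3,\rho^m}$ sum to $O(T^\nu)$. In particular $|\nabla^me|\lesssim T^\nu$.

For the lower orders, use $e_t=\eta-v^\lambda-y_t$. Since $\nu\le1/m$, we have $1\le T^\nu\ell^{-j}$ for $j\ge1$. Together with the bounds on $\lambda$ and $Y_t$, this yields
$$
|\nabla^je_t(t,0)|\lesssim T^\nu\ell^{-j}\qquad(0\le j<m).
$$
Integrating backward from $T$, where these derivatives of $e$ vanish, gives $|\nabla^je(t,0)|\lesssim T^\nu\ell^{m-j}$. Taylor's formula then gives $|\nabla^ne|\lesssim T^\nu\rho^{m-n}$ for $n<m$.

The same argument applies to $e-\tilde e$, since every fixed derivative of $v^\lambda-v^{\tilde\lambda}$ is $O(|\lambda-\tilde\lambda|)$. ∎

### 5.3. Existence up to contact

**Proposition 5.3.** *For small $\eta$ and then small $T$, there are $\lambda=O(T^\nu)$ and a solution of (1.1)–(1.3) on $[0,T)$ with the data of Definition 2.1. It satisfies $\|X_{tt}\|\lesssim1$ and all the estimates above. It is analytic in space for $t<T$ and has the contact properties in Theorems 1.1 and 1.2.*

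*Proof.* Given $\|Z\|\le M$, choose $\lambda$ by Lemma 5.2. By (2.4), (2.5) and Lemmas 5.1–5.2, both $\|\nabla X-\mathrm{Id}\|_2$ and the left side of (3.4) are at most $C\eta+O(T^\nu)$. Also $\|U\|_1\le\|U^\lambda\|_1+O(T^\nu)$. Only the terms $O(T^\nu)$ depend on $M$.

Fix $\eta$ with $C\eta<\varepsilon_0/2$. If $T$ is small depending on $M$, Propositions 3.4 and 4.2 give $\|\mathcal N\|\le M_0$, with $M_0$ independent of $M$ and $T$. Take $M=M_0$. The same results give
$$
\|\mathcal N(Z)-\mathcal N(\tilde Z)\|\lesssim T^\nu\|Z-\tilde Z\|.
$$
Symmetry is preserved by uniqueness for the elliptic problems. Hence $Z\mapsto\mathcal N$ has a fixed point for small $T$.

The map $X(t)$ is a diffeomorphism because $X-\mathrm{id}$ is periodic with small gradient. Moreover $g\approx\tau+|a'|^m>0$. Thus Lemma 2.2 applies. The norms show that $X,U,p$ are analytic for $t<T$, and then so is $h$, by [MN].

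By Lemma 5.1, $X$ converges in $C^m$ and $u,b$ stay bounded. In the limit $g\approx|a'|^m$, so there is exactly one contact point. The vacuum energy is $O(\int\rho^mW^2\,da')=O(1)$. ∎

## 6. Blow-up

We now study the solution of Proposition 5.3. We will use the bound
$$
|\nabla^jU(t)|\lesssim1+\int_0^t(T-s)^{\nu-1-j/m}\,ds.\tag{6.1}
$$

### 6.1. Two dimensions

**Proposition 6.1.** *Items 2 and 3 of Theorem 1.1 hold.*

*Proof.* **The gap.** Since $g_t=-U_2$ and the $3$-jet of $g(T,\cdot)$ vanishes at $0$,
$$
\partial_1^jg(t,0)=\int_t^T\partial_1^jU_2(s,a_*)\,ds\qquad(0\le j\le3).
$$
For $j=0$ this equals $v_*\tau+o(\tau)$, where $v_*=U_2(T,a_*)$. For $j=1,2,3$ it is $o(\ell^{4-j})$ by (6.1). The derivative $\partial_1^4g$ is continuous up to time $T$.

Put $x_*=\Xi(T,0)=\Xi(t,0)+O(\tau)$, and regard $g$ as a function of $x_1$. We have $g\approx\tau+|x_1-x_*|^4$. Taylor's formula therefore gives $v_*>0$ and, for some $L>0$,
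$$
\tau^{-1}g(t,x_*+\ell y)\longrightarrow v_*\big(1+(y/L)^4\big)\quad\text{locally uniformly in }y.\tag{6.2}
$$

**The field.** By (1.2), $|\partial_{x_2}h|=|\partial_{x_1}h|$. In the coordinates on $S$ this implies
$$
g^{-1}|\partial_zh|\le C|\partial_{a_1}h|+C|\partial_{a_1}g|\,g^{-1}|\partial_zh|.
$$
The last term can be absorbed, so $|\partial_zh|\lesssim\rho^3W\le\ell^2$.

The flux $\Psi(t)=\int h_1\,dx_2$ across the gap is independent of $x_1$, and $h_2=0$ on the wall. Hence
$$
h=\frac\Psi g\,e_1+O(\ell^2),\qquad I=\Psi\int_{\mathbb T}\frac{dx_1}g+O(\ell^2).
$$
Now use (6.2), dominated convergence and $\int_{\mathbb R}(1+y^4)^{-1}dy=\pi/\sqrt2$. This gives the stated profile on each set $|x_1-x_*|\le R\ell$. Outside that set, both $h$ and the profile are $O(R^{-4}\ell^{-1})$, so the error is uniformly $o(\ell^{-1})$.

The function $\Psi/g$ has one sign and mass $I+o(1)$, and it tends to zero uniformly away from $x_*$. This proves the weak convergence.

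**The plasma.** The boundary condition and $\Pi\le\ell^{-2}$ give $\|p\|_{L^\infty}\approx\ell^{-2}$.

On $a_2=1$, put $Q=U\cdot\partial_1X$. Equation (2.1) gives $Q_t=-\partial_1P+O(\ell^{-1})$. Integrate from $T-2\tau$ to $T-\tau$ and use the profile of $h$. As $\tau\to0$, in the sense of distributions in $y$,
$$
\frac{Q(T-\tau,\ell y)-Q(T-2\tau,\ell y)}\ell\longrightarrow-\Lambda'(y),\qquad\Lambda(y)=\int_1^2\frac{c_1s^{3/2}\,ds}{(s+c_2y^4)^2},
$$
with $c_1,c_2>0$.

If $u$ were bounded in $C^{1,\alpha}$ for some $\alpha\in(0,1)$, then $Q$ would be too. The $y$-derivative of the left side would have Hölder seminorm $O(\ell^\alpha)$, forcing $\Lambda'''=0$. This is impossible, since $\Lambda$ is positive and decays at infinity. ∎

### 6.2. Three dimensions

We compare the field with the solution of a two-dimensional model. Let
$$
G_*=\delta+\kappa_1(1-\cos x_1)+\kappa_2(1-\cos x_2),\qquad\mathcal L=\operatorname{div}(G_*\nabla\,\cdot\,),
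$$
where $\delta>0$ is small and $\kappa_1/\kappa,\ \kappa_2\in[0.99,1.01]$. Let $\phi_*$ be the solution of $\mathcal L\phi_*=0$ that is odd in $x_1$, with $\phi_*-x_1$ periodic. It is even in $x_2$. In the next lemma, $\rho=\min\{1,\sqrt\delta+|x'|\}$.

**Lemma 6.2.** *The function $\mu=\partial_1\phi_*$ has the following properties, with constants depending only on $\kappa$.*

*(a) We have $\mu\ge c$, and $\mu$ varies by a bounded factor on discs of radius $c\rho$. Moreover,*
$$
x_1\le\phi_*\le C\mu\rho\ \text{ on }[0,\pi]\times\mathbb T,\qquad|\nabla^j\phi_*|\le C\mu\rho^{1-j}\quad(1\le j\le3).
$$

*(b) We have $\mu(0)\ge c\delta^{-\kappa/2}$ and $\Delta|\nabla\phi_*|^2(0)=-2\kappa_1\mu(0)^2/\delta$.*

*Proof.* On $[0,\pi]\times\mathbb T$ we have $\mathcal Lx_1=\kappa_1\sin x_1\ge0$, and $\phi_*=x_1$ on the boundary. Hence $\phi_*\ge x_1$ there.

**Signs.** Every vector field $\xi\in H^1(\mathbb T^2)$ satisfies the weighted Bochner identity
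$$
\int G_*\big(|\operatorname{curl}\xi|^2+|G_*^{-1}\operatorname{div}(G_*\xi)|^2\big)=\int G_*\big(|\nabla\xi|^2-\nabla^2\log G_*(\xi,\xi)\big).
$$
Take $\xi=\nabla\phi_*$, for which both sides vanish. Put $\chi=\sin x_1\sin x_2$. The only term on the right that depends on the signs of the components is $2\kappa_1\kappa_2G_*^{-1}\chi\,\xi_1\xi_2$.

By parity, $\xi_2$ vanishes where $\chi$ does. Thus $\tilde\xi=(|\xi_1|,-\operatorname{sgn}(\chi)|\xi_2|)$ lies in $H^1$. Replacing $\xi$ by $\tilde\xi$ does not increase the right side, so $\operatorname{curl}\tilde\xi=\operatorname{div}(G_*\tilde\xi)=0$.

Such fields are determined by their means. The mean of $\tilde\xi$ is a positive multiple of $e_1$, so $\tilde\xi$ is a positive multiple of $\xi$. Therefore $\mu\ge0$ and $\chi\xi_2\le0$. Differentiating $G_*^{-1}\mathcal L\phi_*=0$ gives
$$
\Delta\mu+\nabla\log G_*\cdot\nabla\mu+(\partial_1^2\log G_*)\mu=\kappa_1\kappa_2G_*^{-2}\chi\,\xi_2\le0.\tag{6.3}
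$$

**Part (a).** For $\sqrt\delta\le s\le1$, consider the connected set
$$
A_s=\{s/4\le\rho\le4s\}\cap([0,\pi]\times\mathbb T).
$$
After rescaling by $s$ and dividing the operator by $s^2$, the coefficients near $A_s$ are uniformly elliptic and uniformly smooth. The Harnack inequality, the boundary Harnack principle [CFMS] and the Hopf lemma give a number $m_s$ such that
$$
cm_sx_1\le\phi_*\le Cm_sx_1\quad\text{on }A_s.
$$
Since $\phi_*\ge x_1$, we have $m_s\ge c$. Local elliptic estimates give $|\nabla^j\phi_*|\le Cm_ss^{1-j}$.

On $x_1=0$ we have $\mu\ge cm_s$, and hence the same lower bound holds on a disc of radius $cs$. By (6.3), $\mu$ is a nonnegative supersolution. The weak Harnack inequality [GT, Theorem 8.18], applied along a bounded chain of discs, extends the lower bound to $A_s$. This proves (a).

**Part (b).** Take $k=\kappa/2$ in (3.3). The bracket is at least
$$
-G_*+(1-3\kappa/2)\kappa_1\cos x_1-\kappa\kappa_2/2,
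$$
which is positive on a fixed small disc about $0$ when $\delta$ is small. On the boundary of the right half of this disc, $\phi_*\ge x_1\ge c\sin x_1\,G_*^{-\kappa/2}$. The maximum principle extends the lower bound for $\phi_*$ inside. Differentiating at $0$ gives the bound on $\mu(0)$.

Finally, $\nabla^2\phi_*(0)=0$ and $\xi_2(0)=0$ by parity. Thus $\Delta|\nabla\phi_*|^2(0)=2\mu\Delta\mu(0)$, and (6.3) gives the last identity. ∎

**Proposition 6.3.** *For small $\eta$ and then small $T$, items 2 and 3 of Theorem 1.2 hold. Moreover, $|h|\gtrsim1$ and $|h_1|\ge c|h|$ on $\Gamma(t)$, where $c$ depends only on $\kappa$.*

*Proof.* Fix $t$, and use $x'=\Xi(a')$ and $z$ as coordinates in the vacuum. By symmetry $\Xi(0)=0$, so $\rho$ changes only by a bounded factor. Proposition 3.4 and the chain rule give, for $j\le4$,
$$
|\nabla^j\nabla\phi|\le CW\rho^{-j},\qquad|\nabla^j\phi_z|\le C\eta W\rho^{2-j},\qquad|\nabla^jg|\le C\eta\rho^{2-j}.\tag{6.4}
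$$

**The model gap.** Define $\eta\delta=g(t,0)$ and $\eta\kappa_i=\partial_i^2g(t,0)$. Then $\tau/2\le\delta\le2\tau$.

Lemma 5.1 gives $|\nabla^3Y|\lesssim T^\nu\rho^{-1}$. Direct integration also gives
$$
|\nabla^3Y|\lesssim\int_0^t(T-s)^\nu\rho(s)^{-3}\,ds\lesssim\rho^{-4/7}.
$$
Combining the two bounds, $|\nabla^3Y|\lesssim T^{\nu/3}\rho^{-5/7}$.

It follows from (5.1) that, for small $T$, the function $g/\eta-G_\tau$ has $C^2$ norm at most $C\eta$. Its third derivatives are at most $C\eta\rho^{-5/7}$. This remains true in the variable $x'$, because $\Xi-\mathrm{id}$ obeys the same bounds.

Thus $\kappa_1,\kappa_2$ lie in the required ranges. By symmetry the $2$-jet of $g/\eta-G_*$ vanishes at $0$. Integrating along rays gives
$$
|\nabla^j(g/\eta-G_*)|\le C\eta\rho^{16/7-j}\qquad(j\le3).\tag{6.5}
$$

**Comparison.** Integrating $\operatorname{div}h=0$ across the gap gives
$$
\operatorname{div}\Big(g\nabla\bar\phi-\nabla g\int_0^1z\phi_z\,dz\Big)=0.
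$$
Hence $\mathcal L(\bar\phi-\phi_*)=\operatorname{div}(G_*F)$, where
$$
G_*F=(G_*-g/\eta)\nabla\bar\phi+\eta^{-1}\nabla g\int_0^1z\phi_z\,dz.
$$
Since $W=\rho^{-2/7}$, (6.4) and (6.5) give $|\nabla^jF|\le C\eta\rho^{-j}$ for $j\le3$. As in Lemma 3.2, oddness implies $|\operatorname{div}(G_*F)|\le C\eta|\sin x_1|$.

On the other hand, $-\mathcal L(\phi_*-x_1)=\kappa_1\sin x_1$. The maximum principle on $(0,\pi)\times\mathbb T$ yields
$$
|\bar\phi-\phi_*|\le C\eta(\phi_*-x_1)\le C\eta\mu\rho.
$$
Local Schauder estimates and $\mu\ge c$ then give $|\nabla^j(\bar\phi-\phi_*)|\le C\eta\mu\rho^{1-j}$ for $j\le3$.

By (6.4), the horizontal part of $h/\sigma$ on $\Gamma$ differs from $\nabla\bar\phi$ by at most $C\eta\rho W$, with a factor $\rho^{-1}$ for each derivative. The vertical part obeys the same bound, since $h_3=-\nabla g\cdot h'$ there. Consequently, on $\Gamma$,
$$
h/\sigma=(\nabla\phi_*,0)+\mathcal E,\qquad|\nabla^j\mathcal E|\le C\eta\mu\rho^{-j}\quad(j\le2).
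$$
For small $\eta$, Lemma 6.2 gives the asserted bounds on $|h|$ and $|h_1|$. It also gives
$$
|h(t,X(t,a_*))|\gtrsim\tau^{-\kappa/2},\qquad-\Delta_{x'}P(t,0)\gtrsim\tau^{-1-\kappa}.
$$
The upper bound on $h$ follows from $W\le\tau^{-1/7}$, and the lower bound on $p$ follows from (1.3).

**The velocity gradient.** Along trajectories,
$$
\frac d{dt}\nabla u=-\nabla^2p-(\nabla u)^2+\nabla(b\cdot\nabla b).
$$
We have $|\nabla u|\lesssim\tau^{-2/7}$ by (6.1), and $|\nabla(b\cdot\nabla b)|\lesssim\tau^{-1/2}$ by (2.4). Also $|\nabla p|\lesssim\tau^{-11/14}$.

At $X(t,a_*)$ the interface is horizontal and has bounded curvature. Therefore $(\partial_1^2+\partial_2^2)p=\Delta_{x'}P+O(\tau^{-11/14})$ there. By incompressibility,
$$
-\frac d{dt}\partial_3u_3=-\Delta_{x'}P(t,0)+O(\tau^{-11/14}).
$$
The error is integrable in time, so integration proves item 3. ∎

### 6.3. The blow-up theorem

**Theorem 6.4.** *Let $V,B,H$ be as in Definition 2.1, and let $I\ne0$. Impose (C) if $d=2$. If $d=3$, impose (C) or (F) and let $0<\kappa\le1/6$.*

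*For every sufficiently small $\eta$ there is $T_0>0$ with the following property. For each $T\in(0,T_0)$ there is $\lambda\in\mathcal P$, with $\lambda\to0$ as $T\to0$, such that the data of Definition 2.1 have a solution satisfying items 1–3 of Theorem 1.1 or 1.2.*

*Item 4 also holds if $B$ does not vanish on $\{a_d=1\}$ and, when $d=3$, satisfies $|B_1|\le c_0|B_2|$ there. The constant $c_0>0$ depends only on $\kappa$.*

*Proof.* Items 1–3 follow from Propositions 5.3, 6.1 and 6.3.

On the interface, $b=f_\lambda^{-1}(\nabla X)B$ and $|\nabla X-\mathrm{Id}|\le C\eta$ for small $T$. This proves item 4 when $d=2$. When $d=3$, Proposition 6.3 gives
$$
|b\times h|\ge|b_1h_2-b_2h_1|\ge f_\lambda^{-1}|B_2|\,|h|\,(c-c_0-C\eta)\gtrsim1,
$$
provided $c_0=c/2$ and $\eta$ is small. ∎

The example following Definition 2.1 satisfies all these hypotheses, so Theorems 1.1 and 1.2 follow. In three dimensions the only adjusted quantity is the initial distance from the wall.

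## 7. Nonexistence of analytic splash–squeezes in three dimensions

*Proof of Theorem 1.3.* Suppose the Taylor series of $h$ at $0$ is nonzero. The point $0$ lies in the closure of the vacuum, so $\operatorname{div}h$ and $\operatorname{curl}h$ vanish there to infinite order. The lowest homogeneous part of $h$ is therefore $\nabla\phi_n$, where $\phi_n$ is a nonzero homogeneous harmonic polynomial of degree $n\ge1$.

Tangency gives $\partial_3\phi_n(x',0)=0$. Hence $\Theta=\phi_n(\cdot,0)$ is nonzero, by uniqueness for the Cauchy problem.

After a rotation, $f_+-f_-=Q+O(|x'|^3)$, where $Q=k_1x_1^2+k_2x_2^2$ and $k_1,k_2>0$. Tangency and $\operatorname{div}h=0$ imply $\operatorname{div}\int_{f_-}^{f_+}h'\,dx_3=0$. The lowest-order part of this identity is
$$
\operatorname{div}(Q\nabla\Theta)=0.
$$

Put $y_i=\sqrt{k_i}\,x_i$. The operator $\operatorname{div}(Q\nabla\,\cdot\,)$ sends $y_1^iy_2^j$ to
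$$
\big(k_1i(i+1)+k_2j(j+1)\big)y_1^iy_2^j+k_1i(i-1)y_1^{i-2}y_2^{j+2}+k_2j(j-1)y_1^{i+2}y_2^{j-2}.
$$
For $i+j=n\ge1$, the first coefficient exceeds the sum of the other two by $2k_1i+2k_2j>0$. The matrix of the operator is thus strictly diagonally dominant by columns, and so it is invertible. This forces $\Theta=0$, a contradiction.

The last assertion follows by analytic continuation in the vacuum. ∎
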